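\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}

\begin{document}
\title{The explosion problem for doubly stochastic Yule cascades:\\
A majorizing measure theorem for first passage times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for the explosion of a doubly stochastic Yule cascade, with no assumption on the law of its intensities. The condition is a version, for trees, of the Denjoy--Carleman test for quasi-analyticity. It follows from a theorem that does not involve trees: for independent exponential weights with arbitrary rates, the expected minimum weight over any compact family of sets is given, up to universal constants, by a deterministic functional of majorizing measure type. We also obtain an explosion criterion for exponential first passage percolation on every locally finite graph, criteria for Markov cascades in terms of a single path, and a formula for the order of the minimum weight of a copy of any prescribed graph in the complete graph.
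\end{abstract}

\noindent\textbf{AMS subject classification.} 60J80, 60K35, 60C05, 60H30.

\section{Introduction}\label{intro}
The branching representation of the Navier--Stokes equations found by Le Jan and Sznitman \cite{LJS} leads to a population in which each particle has an exponential lifetime whose rate is itself random. Dascaliuc, Pham, Thomann and Waymire \cite{I,II} isolated this structure under the name of doubly stochastic Yule cascade. They asked when such a population becomes infinite in finite time. The answer decides uniqueness for the scalar equation attached to the cascade. It is also the basic question about first passage percolation on a tree in a dependent random environment. In this paper we answer it for all such cascades.

Let $\cT$ be an infinite, locally finite tree with root $\theta$, and let $\partial\cT$ be the compact space of infinite self-avoiding paths from $\theta$. We write $|v|$ for the height of a vertex, and $v|j$ or $s|j$ for the ancestor at height $j$ of a vertex $v$ or a path $s$. The binary tree is denoted by $\TT$.

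\begin{defi}[Doubly stochastic Yule cascade]
Let $\Lambda=\{\lambda_v\}_{v\in\cT}$ be random variables in $(0,\infty)$ with any joint law. Let $\{T_v\}_{v\in\cT}$ be i.i.d.\ mean one exponential clocks, independent of $\Lambda$. The family $Y_v=T_v/\lambda_v$ is the \emph{doubly stochastic Yule (DSY) cascade} with intensities $\Lambda$.
\end{defi}

\begin{defi}[Explosion time]
Put $\zeta_n=\min_{|v|=n}\sum_{j=0}^nY_{v|j}$. The \emph{explosion time} is
\[
\zeta=\lim_{n\to\infty}\zeta_n=\min_{s\in\partial\cT}\sum_{j=0}^\infty Y_{s|j},
\]
where the second equality follows from K\"onig's lemma. We call the cascade \emph{explosive} if $\PP(\zeta<\infty)>0$.
\end{defi}

The criteria of \cite{I,II} are sufficient conditions for intensities driven by a branching Markov chain. Non-explosion is obtained from a spectral estimate in \cite{I} and from recurrent cut-sets in \cite{II}. Explosion is obtained in \cite{II} by following the child with the larger intensity.

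Exact criteria are known under homogeneity assumptions. Pemantle and Peres \cite{PP94} treated i.i.d.\ passage times on spherically symmetric trees. Amini, Devroye, Griffiths and Olver \cite{ADGO} treated heavy-tailed Galton--Watson trees. The capacity theory of \cite{Lyons,BPP} applies to general trees, but for a property such as explosion its test measures live on the joint space of paths and clock values. On a general network, Lyons, Pemantle and Peres \cite{LPP} bounded the mean passage time below by the effective resistance. That bound cannot be reversed: the standard Yule cascade has finite resistance and does not explode.

Our main theorem determines $\E\zeta$ up to universal constants, for arbitrary deterministic intensities. The paths of a tree may be replaced by those of any locally finite graph, or by any family of subsets of a finite set. In that generality, the closest earlier result we know is the upper bound of Frankston, Kahn, Narayanan and Park \cite{FKNP} for spread families with i.i.d.\ weights. It involves a single scale and is not sharp in general. The two-sided estimate below plays, for minima of exponential weights, the role that the Fernique--Talagrand theorem \cite{Tal87} plays for Gaussian suprema.

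\begin{rem}
The counting argument in Lemma \ref{count} is the minimal fragment argument of Park and Pham \cite{PaPh}, which grew out of \cite{ALWZ,FKNP}. They also used it for suprema of positive processes \cite{PaPh2}, within the program of Talagrand \cite{Tal10}. What is added here is a version that keeps track of the accumulated cost through all time scales, together with a functional for which the resulting bound has a converse.
\end{rem}

\section{Main results and organization of the paper}\label{results}
Let $\cE$ be a countable set and let $Y_e\sim{\rm Exp}(\lambda_e)$, $e\in\cE$, be independent, with deterministic $\lambda_e\in(0,\infty)$. Let $\cH$ be a nonempty family of subsets of $\cE$, and put
\[
\zeta=\inf_{H\in\cH}\sum_{e\in H}Y_e .
\]
We make only a compactness assumption.
\begin{enumerate}
\item[(K)] The subsets of $\cE$ that contain a member of $\cH$ form a closed subset of $\{0,1\}^\cE$.
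\end{enumerate}
This is automatic when $\cE$ is finite. By K\"onig's lemma, it holds for the infinite self-avoiding paths from a given vertex of a locally finite graph, with weights on either edges or vertices.

For a finite set $A\subset\cE$, write $\lambda^A=\prod_{e\in A}\lambda_e$. By a \emph{mass distribution} we mean a function $m\ge0$ on the nonempty finite subsets of $\cE$ with $\sum_Am(A)\le1$. With the convention $\sup\emptyset=0$, define
\begin{equation}\label{gamma}
L_m(H)=\sum_{k=1}^\infty\ \sup_{\substack{A\subset H\\ k\le|A|<\infty}}\left(\frac{m(A)}{\lambda^A}\right)^{1/|A|},
\qquad
\gamma=\sup_m\inf_{H\in\cH}L_m(H).
\end{equation}
For lower bounds it is convenient to have the larger quantities
\[
\bar L_m(H)=\sum_{k=1}^\infty\ \sup_{j\ge k}\Bigg(\sum_{A\subset H,\,|A|=j}\frac{m(A)}{\lambda^A}\Bigg)^{1/j},
\qquad
\bar\gamma=\sup_m\inf_{H\in\cH}\bar L_m(H).
\]

\begin{thm}\label{main}
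For all intensities and every family $\cH$ satisfying \textup{(K)},
\[
\frac{\gamma}{300}\le\frac{\bar\gamma}{300}\le\E\zeta\le2^{15}\gamma .
\]
\end{thm}

\begin{cor}\label{graphs}
Under \textup{(K)}, either $\E\zeta<\infty$ or $\zeta=\infty$ a.s. The second case occurs if and only if there is a mass distribution $m$ such that $L_m(H)=\infty$ for every $H\in\cH$.
\end{cor}

Both statements are proved in Section \ref{proofmain}. In particular, Corollary \ref{graphs} characterizes explosion for exponential first passage percolation on every locally finite graph.

On a tree, the criterion simplifies. For a probability measure $\mu$ on $\partial\cT$, let $\mu(v)$ be the mass of the paths through $v$. For $s\in\partial\cT$, put
\begin{equation}\label{Imu}
\Theta_\mu(s,r)=\sup_{n\ge0}\ \mu(s|n)\prod_{j=0}^n\max\Big\{1,\frac r{\lambda_{s|j}}\Big\},
\qquad
I_\mu(s)=\int_1^\infty\log\Theta_\mu(s,r)\,\frac{dr}{r^2}.
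\end{equation}
The term $n=0$ shows that $\Theta_\mu\ge1$.

\begin{thm}\label{tree}
For deterministic intensities on $\cT$, exactly one of the following holds.
\begin{enumerate}[(i)]
\item There is $\mu$ such that $I_\mu(s)=\infty$ for every $s\in\partial\cT$. In this case $\zeta=\infty$ a.s.
\item There is $\mu$ such that $\mu(I_\mu<\infty)>0$. In this case $\E\zeta<\infty$, and $\mu$ can be chosen with $\int I_\mu\,d\mu\le1+4\E\zeta$.
\end{enumerate}
Hence, for every DSY cascade, $[\zeta<\infty]$ coincides up to a null set with the event that the intensities satisfy \textup{(ii)}.
\end{thm}

The proof is in Section \ref{prooftree}. For Markov intensities, one would also like a test that involves only the transition probability along a path.

Let $S$ be a standard Borel space and let $\lambda:S\to(0,\infty)$ be measurable. Let $K(x,dy_1\,dy_2)$ be a probability kernel whose two marginals both equal $p(x,dy)$. The \emph{Markov cascade} started at $a$ has intensities $\lambda(X_v)$, $v\in\TT$, where $X_\theta=a$. Given the states up to height $n$, the pairs of children of the vertices $v$ with $|v|=n$ are independent with laws $K(X_v,\cdot)$. We say that \emph{siblings are independent} if $K(x,\cdot)=p(x,\cdot)\otimes p(x,\cdot)$.

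Let $P$ be the law of the Markov chain $(x_n)_{n\ge0}$ with kernel $p$ and $x_0=a$. Call a probability law $Q$ on sequences \emph{admissible} if, for each $n$, the law of $(x_0,\dots,x_n)$ under $Q$ has a density $D_n$ with respect to its law under $P$. Put
\[
\rho_n(r)=2^{-n}D_n\prod_{j=0}^n\max\Big\{1,\frac r{\lambda(x_j)}\Big\},
\]
\[
J_*=\int_1^\infty\log\Big(\sup_n\rho_n(r)\Big)\frac{dr}{r^2},
\qquad
J^*=\int_1^\infty\log\Big(\sum_n\rho_n(r)\Big)\frac{dr}{r^2}.
\]

\begin{thm}\label{markov}
Consider a Markov cascade started at $a$.
\begin{enumerate}[(i)]
\item If $Q(J^*<\infty)>0$ for some admissible $Q$, the cascade is explosive.
\item If the cascade is explosive, then $Q(J_*<\infty)=1$ for some admissible $Q$.
\item If siblings are independent, the cascade is explosive if and only if $Q(J^*<\infty)=1$ for some admissible $Q$.
\end{enumerate}
\end{thm}

No reversibility, recurrence or irreducibility is assumed. The proof is in Section \ref{proofmarkov}. A gap between (i) and (ii) is unavoidable, because $p$ alone does not always determine explosion (Section \ref{coupling}).

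Section \ref{prelim} collects some elementary facts. Section \ref{examples} treats probabilistic models, including symmetric ones in which the optimization can be carried out explicitly. Section \ref{equations} gives the consequence for differential equations.

\section{Preliminary notions}\label{prelim}
Write $Y(H)=\sum_{e\in H}Y_e$. Choose finite sets $\cE_N\uparrow\cE$, and let $\zeta^{(N)}=\min_{H\in\cH}Y(H\cap\cE_N)$.

\begin{lem}\label{tail}
Under \textup{(K)}, the infimum defining $\zeta$ is attained and $\zeta^{(N)}\uparrow\zeta$. Moreover, if $x>0$ and $\PP(\zeta\le x)=q>0$, then $\E\zeta\le x/q$.
\end{lem}
\begin{proof}
A subsequence of minimizers for $\zeta^{(N)}$ converges in $\{0,1\}^\cE$ to a set $H$, which contains a member of $\cH$ by (K). For every $M$ we have $Y(H\cap\cE_M)\le\lim_N\zeta^{(N)}\le\zeta$. This proves the first assertion.

The coordinatewise minimum of $k$ independent copies of $Y$ has the law of $Y/k$. Since $\zeta$ is increasing and homogeneous in $Y$, it follows that $\PP(\zeta>kx)\le(1-q)^k$. Summing over $k\ge0$ gives the second assertion.
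\end{proof}

For a sequence $a=(a_j)_{j\ge1}$ in $[0,\infty]$, define
\[
\cC(a)=\sum_{k\ge1}\sup_{j\ge k}a_j^{1/j},
\qquad
\varphi_a(t)=\log^+\sup_{j\ge1}\frac{a_j}{t^j}\quad(t>0).
\]
The function $\varphi_a$ is nonincreasing. We have $L_m(H)=\cC(a)$ and $\bar L_m(H)=\cC(\bar a)$, where
\begin{equation}\label{aj}
a_j=\sup_{A\subset H,\,|A|=j}\frac{m(A)}{\lambda^A},
\qquad
\bar a_j=\sum_{A\subset H,\,|A|=j}\frac{m(A)}{\lambda^A}.
\end{equation}
The next lemma is a quantitative form of the classical equivalence between the series and integral tests for quasi-analyticity (compare \cite[Ch.\ 19]{Rudin}).

\begin{lem}\label{carleman}
For every $\tau>0$,
\[
\int_0^\infty\varphi_a\,dt\le\cC(a)\le e\int_0^\infty\varphi_a\,dt\le e\left(\int_0^\tau\varphi_a\,dt+\tau\exp\varphi_a(\tau)\right).
\]
\end{lem}
\begin{proof}
Let $b_k=\sup_{j\ge k}a_j^{1/j}$. Since $a_j^{1/j}\le b_k$ for $k\le j$, we have $\varphi_a(t)\le\sum_k\log^+(b_k/t)$. The first inequality follows from
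\begin{equation}\label{logint}
\int_0^\infty\log^+(b/t)\,dt=\int_0^\infty\log^+(br)\,\frac{dr}{r^2}=b .
\end{equation}
If $b_k>et$, then $a_jt^{-j}>e^j$ for some $j\ge k$. Thus $\varphi_a(t)\ge{\rm card}\{k:b_k>et\}$, and integration gives the second inequality. For $t\ge\tau$ and $j\ge1$, we have $a_jt^{-j}\le(\tau/t)\exp\varphi_a(\tau)$. The third inequality then follows from \eqref{logint}.
\end{proof}

Our first moment estimates use the damping factor $\omega(y)=\min\{1,(2y)^{-2}\}$, whose integral over $(0,\infty)$ is one. The density of $Y\sim{\rm Exp}(\lambda)$ is at most $\lambda$. Therefore, for $t>0$,
\begin{equation}\label{omega}
\E\,\omega(Y/t)\le\lambda t,
\qquad
-\log\omega(y/t)=2\log^+(2y/t),
\qquad
\int_0^\infty-\log\omega(y/t)\,dt=4y .
\end{equation}

\section{Proof of Theorem \ref{main}}\label{proofmain}
\subsection{The lower bound}
Clearly $\gamma\le\bar\gamma$. We may assume that $\E\zeta<\infty$. Fix $\tau>\E\zeta$ and a mass distribution $m$, and put
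\[
Z_t=\sum_Am(A)\prod_{e\in A}\frac{\omega(Y_e/t)}{\lambda_et}.
\]
By independence and \eqref{omega}, $\E Z_t\le1$. Hence there is an outcome for which
\begin{equation}\label{outcome}
\frac\zeta\tau+\frac1\tau\int_0^\tau Z_t\,dt+Z_\tau\le3 .
\end{equation}
Fix this outcome, take $H\in\cH$ with $Y(H)=\zeta$, and let $\bar a$ be as in \eqref{aj}. Since $\omega\le1$,
\[
\sum_j\bar a_jt^{-j}\le Z_t\prod_{e\in H}\omega(Y_e/t)^{-1},
\qquad\text{so}\qquad
\varphi_{\bar a}(t)\le\log^+Z_t+2\sum_{e\in H}\log^+(2Y_e/t).
\]
Using $\log^+u\le u/e$, \eqref{omega} and \eqref{outcome}, we get
\[
\int_0^\tau\varphi_{\bar a}\,dt\le\int_0^\tau Z_t\,dt+4\zeta\le12\tau,
\qquad
\varphi_{\bar a}(\tau)\le\frac{Z_\tau+4\zeta/\tau}{e}\le\frac{12}e<\log83 .
\]
Lemma \ref{carleman} gives $\bar L_m(H)\le95e\tau<300\tau$. As $m$ and $\tau>\E\zeta$ were arbitrary, $\bar\gamma\le300\,\E\zeta$.

\subsection{The upper bound}
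The value of $\gamma$ for the family $\{H\cap\cE_N:H\in\cH\}$ is obtained by restricting the supremum in \eqref{gamma} to distributions on subsets of $\cE_N$. It is thus at most the value for $\cH$. By Lemma \ref{tail} and monotone convergence, we may assume that $\cE$ is finite.

Fix a finite $\tau>\gamma$. By Lemma \ref{tail}, it is enough to prove
\begin{equation}\label{goal}
\PP(\zeta\le2^{14}\tau)\ge\tfrac12 .
\end{equation}
We will construct a mass distribution $m$ from the random weights. The definition of $\gamma$ then supplies a member $H$ with $L_m(H)<\tau$. Finally, we trade the elements of $H$ for light ones, one time scale after another.

\medskip\noindent\textbf{Time scales.}
Realize $Y_e$ as the first point of a Poisson process of rate $\lambda_e$, independently for $e\in\cE$. For $k\in\mathbb Z$, put $t_k=2^{k+11}\tau$. Let $W_k$ be the set of $e$ whose process has a point in $(t_k,2t_k]$. The events $[e\in W_k]$ are mutually independent. Their probabilities $p_{e,k}$ satisfy
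\begin{equation}\label{odds}
\frac{p_{e,k}}{1-p_{e,k}}=\exp(\lambda_et_k)-1\ge\lambda_et_k .
\end{equation}

Fix $k_0<0$ with $t_{k_0}|\cE|\le\tau$. For $k\ge k_0$ and $F\subset\cE$, define
\[
y_k(e)=\min\{2t_i:\ k_0\le i<k,\ e\in W_i\},
\qquad
c_k(F)=\min_{H\in\cH}\sum_{e\in H\setminus F}y_k(e),
\]
with $\min\emptyset=\infty$. Thus $c_k(F)$ is the cost of completing $F$ to a set containing a member of $\cH$, using only the scales below $k$. The function $c_k$ depends only on $\{W_i\}_{i<k}$. Since $Y_e\le y_k(e)$,
\begin{equation}\label{ends}
c_{k_0}(H)=0\quad(H\in\cH),
\qquad
\zeta\le c_k(\emptyset)\quad(k\ge k_0).
\end{equation}
The inclusion $H\setminus F\subset(H\setminus G)\cup(G\setminus F)$ shows that
\begin{equation}\label{step}
c_{k+1}(F)\le c_k(G)+2t_k|G|
\qquad\text{whenever }G\subset F\cup W_k .
\end{equation}

\medskip\noindent\textbf{The mass distribution.}
For $n\ge0$ and $U\subset\cE$, let
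\[
\kappa_{k,n}(U)=\min\{c_k(G):\ G\subset U,\ |G|\le n\}.
\]
Say that $F$ is \emph{$(k,n)$-essential} if $F\cap W_k=\emptyset$ and
\[
\kappa_{k,n}\big((W_k\cup F)\setminus\{e\}\big)>\kappa_{k,n}(W_k\cup F)
\qquad\forall\,e\in F .
\]

\begin{lem}\label{count}
For all $k\ge k_0$ and $n\ge1$,
\[
\E\sum_{F\ (k,n)\text{-essential}}\lambda^Ft_k^{|F|}\le2^n .
\]
\end{lem}
\begin{proof}
Condition on $\{W_i\}_{i<k}$. This fixes $\kappa_{k,n}$ and does not change the law of $W_k$. For each $U$, choose a minimizer $G(U)$ in the definition of $\kappa_{k,n}(U)$. Deleting from $U$ an element outside $G(U)$ does not change $\kappa_{k,n}(U)$. So, if $F$ is essential when $W_k=W$, then $F\subset G(W\cup F)$. Consequently, each $U$ arises as $W\cup F$ from at most $2^n$ such pairs $(W,F)$.

For disjoint $W$ and $F$, \eqref{odds} gives
\[
\PP(W_k=W)\,\lambda^Ft_k^{|F|}\le\PP(W_k=W\cup F).
\]
Summing over the pairs, the expectation is at most $2^n\sum_U\PP(W_k=U)=2^n$.
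\end{proof}

For nonempty $A\subset\cE$, define
\begin{equation}\label{m}
m(A)=\sum_{k\ge k_0}\sum_{n\ge1}2^{-|k|-3-2n}\,\lambda^At_k^{|A|}\,\mathbf 1_{[A\text{ is }(k,n)\text{-essential}]} .
\end{equation}
By Lemma \ref{count}, $\E\sum_Am(A)\le3/8$. Hence $m$ is a mass distribution with probability at least $1/2$. The rest of the argument is deterministic and takes place on this event.

Since $\gamma<\tau$, there is $H\in\cH$ with $L_m(H)<\tau$. Let $a$ be as in \eqref{aj} and write $\varphi=\varphi_a$. Every $a_j^{1/j}$ is less than $\tau$. Together with Lemma \ref{carleman}, this gives
\begin{equation}\label{phi}
\varphi(\tau)=0,
\qquad
\int_0^\infty\varphi\,dt\le\tau .
\end{equation}

\medskip\noindent\textbf{Shrinking $H$.}
Start with $F_{k_0}=H$. Given $F_k$, put $n_k=|F_k|$. Let $F_{k+1}$ be minimal under inclusion among the sets $F\subset F_k$ for which
\[
\kappa_{k,n_k}(W_k\cup F)\le c_k(F_k).
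\]
Such sets exist, because $F_k$ is one. By minimality, $F_{k+1}$ is disjoint from $W_k$ and is $(k,n_k)$-essential. Applying \eqref{step} to a minimizer for $\kappa_{k,n_k}(W_k\cup F_{k+1})$, we obtain
\begin{equation}\label{cost}
c_{k+1}(F_{k+1})\le c_k(F_k)+2t_kn_k .
\end{equation}

We claim that
\begin{equation}\label{contract}
n_{k+1}\le\frac{n_k}4+d_k,
\qquad
d_k=\begin{cases}\frac18\big(2\varphi(2^k\tau)+|k|\big)&\text{if }k<0,\\[2pt] 0&\text{if }k\ge0.\end{cases}
\end{equation}
We may assume that $n_{k+1}\ge1$, and then $n_k\ge1$ too. Since $F_{k+1}\subset H$ is $(k,n_k)$-essential, \eqref{m} gives $a_{n_{k+1}}\ge2^{-|k|-3-2n_k}t_k^{n_{k+1}}$. Therefore, for every $t>0$,
\[
n_{k+1}\log_2(t_k/t)\le2n_k+|k|+3+2\varphi(t).
\]
For $k<0$, take $t=2^k\tau$. The left side is $11n_{k+1}$, and $3\le3n_{k+1}$. For $k\ge0$, take $t=\tau$. The left side is $(k+11)n_{k+1}$, while $k+3\le(k+3)n_{k+1}$ and $\varphi(\tau)=0$. In both cases \eqref{contract} follows.

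By \eqref{contract}, $F_k$ is empty for large $k$, so $\Sigma=\sum_{k\ge k_0}t_kn_k$ is finite. Multiplying \eqref{contract} by $t_{k+1}=2t_k$ and summing gives
\[
\Sigma\le\tau+\frac12\Sigma+2\sum_{k<0}t_kd_k .
\]
Because $\varphi$ is nonincreasing, \eqref{phi} implies $\sum_{k<0}2^k\tau\,\varphi(2^k\tau)\le2\tau$. Also $\sum_{k<0}2^k|k|=2$. Thus $\sum_{k<0}t_kd_k\le\frac34\,2^{11}\tau$, and $\Sigma\le(2+3\cdot2^{11})\tau$. Finally, \eqref{ends} and \eqref{cost} yield
\[
\zeta\le2\Sigma\le2^{14}\tau .
\]
This proves \eqref{goal} and the theorem.\qed

\subsection{Proof of Corollary \ref{graphs}}
The dichotomy follows from Lemma \ref{tail}. By Theorem \ref{main}, the second case is equivalent to $\gamma=\infty$. This certainly holds if $L_m\equiv\infty$ on $\cH$ for some $m$.

Conversely, suppose that $\gamma=\infty$. Choose $m_i$ with $\inf_HL_{m_i}(H)\ge4^i$, and let $m=\sum_{i\ge1}2^{-i}m_i$. Since $2^{-i/|A|}\ge2^{-i}$, we have $L_m(H)\ge2^{-i}L_{m_i}(H)\ge2^i$ for all $i$ and all $H\in\cH$.\qed

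\section{Proof of Theorem \ref{tree}}\label{prooftree}
For $r\ge1$, put
\[
g_r(\lambda,y)=\begin{cases}1&\text{if }\lambda\ge r,\\ (r/\lambda)\,\omega(ry)&\text{if }\lambda<r.\end{cases}
\]
By \eqref{omega} with $t=1/r$, for $Y\sim{\rm Exp}(\lambda)$,
\begin{equation}\label{g}
\E g_r(\lambda,Y)\le1,
\qquad
\max\Big\{1,\frac r\lambda\Big\}\le\frac{g_r(\lambda,y)}{\omega(ry)},
\qquad
\int_1^\infty-\log\omega(ry)\,\frac{dr}{r^2}\le4y .
\end{equation}
We also use the maximal inequality. If $Z$ is the supremum of a nonnegative supermartingale with initial mean at most one, then $\PP(Z>x)\le1/x$, and hence $\E\log^+Z\le1$.

\begin{lem}\label{allpaths}
For each probability measure $\mu$ on $\partial\cT$, there is a random variable $R\ge0$ with $\E R\le1$ such that
\[
I_\mu(s)\le R+4\sum_{j\ge0}Y_{s|j}
\qquad\forall\,s\in\partial\cT .
\]
\end{lem}
\begin{proof}
For fixed $r$, the sequence
\[
\sum_{|v|=n}\mu(v)\prod_{j=0}^ng_r(\lambda_{v|j},Y_{v|j}),\qquad n\ge0,
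\]
is a nonnegative supermartingale with initial mean at most one. Let $Z_r$ be its supremum. By \eqref{g}, $\Theta_\mu(s,r)\le Z_r\prod_j\omega(rY_{s|j})^{-1}$ for every $s$. Take logarithms and integrate. The claim holds with $R=\int_1^\infty r^{-2}\log^+Z_r\,dr$.
\end{proof}

Regard the paths as sets of vertices, and let $\cH$ be their family. By Corollary \ref{graphs}, either $\E\zeta<\infty$ or $\zeta=\infty$ a.s. We show that the first case implies the existence statement in (ii), that the second implies the one in (i), and that these two statements are incompatible.

Suppose that $\E\zeta<\infty$. Order the children of each vertex. Let $\xi$ be the lexicographically first path in the compact set of minimizing paths, and let $\mu$ be the law of $\xi$. The function $I_\mu$ is deterministic, so Lemma \ref{allpaths} gives
\[
\int I_\mu\,d\mu=\E I_\mu(\xi)\le1+4\E\zeta .
\]

Suppose next that $\zeta=\infty$ a.s., and take $m$ from Corollary \ref{graphs}. For each nonempty finite $A$ that lies on some infinite path, choose one such path $s_A$. Let $\mu$ be any probability measure dominating $\sum_Am(A)\delta_{s_A}$. If $A$ lies on $s$ and its highest vertex is $s|n$, then $s_A$ passes through $s|n$. Hence
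\[
\frac{m(A)r^{|A|}}{\lambda^A}\le\mu(s|n)\prod_{j=0}^n\max\Big\{1,\frac r{\lambda_{s|j}}\Big\}.
\]
For the sequence $a$ in \eqref{aj} with $H=s$, this gives $\varphi_a(1/r)\le\log\Theta_\mu(s,r)$. Therefore
\[
\varphi_a(1)\le\int_0^1\varphi_a\,dt\le I_\mu(s).
\]
Since $\cC(a)=L_m(s)=\infty$, Lemma \ref{carleman} with $\tau=1$ forces $I_\mu(s)=\infty$.

Finally, suppose that $\mu(I_\mu<\infty)>0$, and let $\nu$ be any probability measure on $\partial\cT$. Under $\mu$, the ratios $\nu(s|n)/\mu(s|n)$ form a nonnegative supermartingale. Their supremum $B(s)$ is thus finite $\mu$-a.e. As $I_\nu\le I_\mu+\log B$, some path has $I_\nu(s)<\infty$. So no $\nu$ satisfies (i).

The statement for DSY cascades follows by conditioning on $\Lambda$. The set of intensities satisfying (ii) is measurable, since it is the set on which the conditional mean of $\zeta$ is finite.\qed

\section{Proof of Theorem \ref{markov}}\label{proofmarkov}
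We combine Theorem \ref{tree} and \eqref{g} with three classical devices: the first successful path in lexicographic order \cite{BPP}, the size-biased measure of a multiplicative cascade \cite{KP}, and comparison of trees by concavity \cite{PP94}.

\subsection{Necessity}
Suppose that $q=\PP(\zeta\le t)>0$ for some finite $t$. Call a path \emph{good} if its total time is at most $t$. On $[\zeta\le t]$, let $\xi$ be the lexicographically first good path.

Let $\tilde P$ be the law of the labels $(x_n,y_n)=(X_{s|n},Y_{s|n})$ along a fixed path $s$. It does not depend on $s$. Let $\tilde Q$ be the law of the labels along $\xi$, conditioned on $[\zeta\le t]$. Then $\sum_ny_n\le t$ holds $\tilde Q$-a.s. Summing over the $2^n$ possible values of $\xi|n$, we see that the first $n+1$ labels have a density $\tilde D_n$ with respect to $\tilde P$, and
\begin{equation}\label{supbound}
\sup_n2^{-n}\tilde D_n\le1/q .
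\end{equation}
In particular, the law $Q$ of $(x_n)$ under $\tilde Q$ is admissible.

By \eqref{g}, $M_n=D_n\prod_{j\le n}g_r(\lambda(x_j),y_j)$ is a $\tilde P$-supermartingale with initial mean at most one. The same is then true of $M_n/\tilde D_n$ under $\tilde Q$. Writing $Z_r=\sup_nM_n/\tilde D_n$, we have
\begin{equation}\label{rho}
\rho_n(r)\le2^{-n}\tilde D_n\,Z_r\prod_{j\ge0}\omega(ry_j)^{-1}.
\end{equation}
From \eqref{g}, \eqref{supbound} and the maximal inequality, $\E_QJ_*\le\log(1/q)+1+4t$. This proves (ii).

Now let siblings be independent. Given the labels up to a vertex $v$ of height $n$, let $\phi_n$ be the probability that a good path passes through a specified child of $v$. It depends only on those labels.

The event $[\xi|n=v]$ requires a good path through $v$. It also requires that no good path pass through the first child of $v|j$ whenever $v|(j+1)$ is the second child. Given the labels up to $v$, these requirements are independent. Summing over $v$ gives
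\[
q\tilde D_n=(2\phi_n-\phi_n^2)\prod_{j<n}(2-\phi_j).
\]
Consequently,
\[
\sum_n2^{-n}\tilde D_n\le\frac4q\sum_n\frac{\phi_n}2\prod_{j<n}\Big(1-\frac{\phi_j}2\Big)\le\frac4q ,
\]
since the last series telescopes. Inserting this in \eqref{rho} yields $\E_QJ^*\le\log(4/q)+1+4t$. This is the necessity in (iii).

\subsection{Sufficiency for independent siblings}
Suppose that $Q(J^*<\infty)>0$. Condition $Q$ on an event $[J^*\le C_0]$ of positive probability. This increases the densities $D_n$ by at most a common constant factor. We may therefore assume that $J^*\le C$ holds $Q$-a.s. As $\rho_n$ is nondecreasing in $r$, we get $\sum_n2^{-n}D_n\le\exp C$. So the numbers $\varepsilon_n=\E_Q[2^{-n}D_n]$ are summable.

Put $\Delta_v=2^{-|v|}D_{|v|}(X_{v|0},\dots,X_v)$. For $N\ge|v|$, let $\nu_N(v)$ be the sum of $\Delta_u$ over the vertices $u$ of height $N$ in the subtree rooted at $v$. This is a martingale in $N$. Grouping pairs of vertices by their last common ancestor gives
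\[
\sum_{|v|=n}\E\,\nu_N(v)^2=\varepsilon_N+\frac12\sum_{j=n}^{N-1}\varepsilon_j .
\]
Thus $\nu_N(v)$ converges in $L^2$. The limits $\nu(v)$ define a random measure $\nu$ on $\partial\TT$ with $\E\nu(\theta)=1$. It has no atoms a.s., because $\E\sum_{|v|=n}\nu(v)^2\to0$.

Let $\hat\PP(dX,ds)=\PP(dX)\,\nu(ds)$, and denote by $s_j'$ the sibling of $s|(j+1)$. Let $f\ge0$ be a function of the states along $s$ up to a height $N>j$. Summing over the values of $s|N$ and using the independence of siblings, we get
\[
\hat\E f=\E_Qf,
\qquad
\hat\E[f\,\nu(s_j')]=\E_Q[f\,2^{-j-1}D_j].
\]
Hence the states along $s$ have law $Q$. Given all these states, the conditional mean of
\[
V(r)=\sum_{j\ge0}\nu(s_j')\prod_{i=0}^j\max\Big\{1,\frac r{\lambda(X_{s|i})}\Big\}
\]
is $\frac12\sum_j\rho_j(r)$. Since $\rho_0\ge1$, Jensen's inequality gives
\[
\hat\E\int_1^\infty\log(1+V(r))\,\frac{dr}{r^2}\le C+\log2 .
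\]

On the event $[\nu(\theta)>0]$, which has positive probability, put $\mu=\nu/\nu(\theta)$. As $\nu$ has no atoms, $\nu(s|n)=\sum_{j\ge n}\nu(s_j')$. It follows that $\Theta_\mu(s,r)\le V(r)/\nu(\theta)$. So, a.s.\ on this event, $I_\mu<\infty$ holds $\mu$-a.e. By Theorem \ref{tree}, the cascade is explosive. This completes the proof of (iii), and proves (i) for independent siblings.

\subsection{Sufficiency for dependent siblings}
Let $F_n(x,t)=\PP_x(\zeta_n\le t)$ for the kernel $K$, and let $G_n$ be the same function for $p\otimes p$. Both vanish for $t<0$. Write $pF(x,t)=\int F(y,t)\,p(x,dy)$ and $\psi(u)=2u-u^2$, and let $Y\sim{\rm Exp}(\lambda(x))$.

Condition on the first generation. Since $u+u'-uu'\ge\frac12(\psi(u)+\psi(u'))$, we have
\[
F_{n+1}(x,t)\ge\E\big[(p\,\psi(F_n))(x,t-Y)\big],
\qquad
G_{n+1}(x,t)=\E\big[\psi\big(pG_n(x,t-Y)\big)\big].
\]
Now $\psi(F_0)\ge F_0=G_0$, and $\psi$ is increasing and concave on $[0,1]$. If $\psi(F_n)\ge G_n$, then
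\[
\psi(F_{n+1}(x,t))\ge\psi\big(\E[pG_n(x,t-Y)]\big)\ge G_{n+1}(x,t).
\]
By induction, $2F_n\ge G_n$ for all $n$. Letting $n\to\infty$, we see that explosion for $p\otimes p$ implies explosion for $K$. This proves (i).\qed

\section{Examples from probabilistic models}\label{examples}
\subsection{Spherically symmetric cascades}
Suppose that the intensity $\lambda_n$ and the number of children of a vertex depend only on its height $n$. Let $M_n$ be the number of vertices of height $n$.

\begin{prop}\label{spherical}
The cascade is explosive if and only if
\[
\int_1^\infty\log\Bigg(\sup_{n\ge0}\frac1{M_n}\prod_{j=0}^n\max\Big\{1,\frac r{\lambda_j}\Big\}\Bigg)\frac{dr}{r^2}<\infty .
\]
\end{prop}
\begin{proof}
For the uniform measure $\mu$, this integral equals $I_\mu(s)$ for every $s$. Apply Theorem \ref{tree}.
\end{proof}

A single path gives the test $\sum1/\lambda_j<\infty$ for pure birth processes. For $\lambda_j\equiv1$ and log-convex $M_n$, the condition says that the Denjoy--Carleman class of $(M_n)$ is not quasi-analytic. It then reduces to $\sum M_{n-1}/M_n<\infty$, the test of \cite{PP94}.

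For an example that mixes the two effects, take $\cT=\TT$ and integers $1\le g_1\le g_2\le\cdots$. Put $\lambda_n=1$ at the heights $n=g_1+\dots+g_k$, and $\lambda_n=2^n$ elsewhere. By \eqref{logint}, the latter heights contribute at most $2$ to the integral. Without them, the supremum is $\prod_k\max\{1,r2^{-g_k}\}$. The cascade therefore explodes if and only if $\sum_k2^{-g_k}<\infty$. Here $\sum_j1/\lambda_{s|j}=\infty$ along every path. So no path chosen from the intensities alone, greedily or otherwise, detects the explosion.

\subsection{The greedy and cut-set criteria}
The two sufficient conditions of \cite{II} correspond to particular measures in Theorem \ref{tree}. The greedy condition produces a path $s$ with $\sum_j1/\lambda_{s|j}<\infty$. For $\mu=\delta_s$, this sum bounds $I_\mu(s)$ by \eqref{logint}.

For the cut-set condition, suppose that the states along each path of $\TT$ form a Markov chain with the same kernel, started at $a$. Assume that $\lambda\le c$ on a measurable set $A\subset S$. Assume also that, for some $C\ge1$ and $b>2$,
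\[
P_x(x_1\notin A,\dots,x_n\notin A)\le Cb^{-n}
\qquad(x\in A\cup\{a\},\ n\ge1).
\]
Let $N(v)$ be the number of $j\in\{1,\dots,|v|\}$ with $X_{v|j}\in A$. Decomposing a path at its visits to $A$ gives
\[
\E\sum_v\delta^{N(v)}\le\sum_{k\ge0}(2\delta)^k\Big(\frac{Cb}{b-2}\Big)^{k+1},
\]
which is finite for small $\delta>0$.

Almost surely, then, $N(s|n)\to\infty$ along every path, and some $\mu$ satisfies $\mu(v)\ge\delta^{N(v)}/\sum_u\delta^{N(u)}$ for all $v$. For this measure, $\Theta_\mu(s,r)=\infty$ whenever $r>c/\delta$. So the cascade does not explode. The conditional independence of subtrees assumed in \cite{II} is not needed.

\subsection{Dependence on the coupling of siblings}\label{coupling}
Take $S=\{0,1,2,\dots\}$, $a=1$ and $\lambda(k)=2^k$. Let $p(0,0)=1$, and let $p(k,k+1)=p(k,0)=1/2$ for $k\ge1$.

If exactly one child of each nonzero state moves up, there is a path with intensities $2,4,8,\dots$, and the cascade explodes. If siblings are independent, the nonzero states form a nondegenerate critical Galton--Watson tree, which is finite a.s. All other intensities equal one, so the cascade does not explode. Thus no condition on $p$ and $\lambda$ alone can be exact for every coupling.

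\subsection{Random minimum-weight problems}
Let $\cE$ be finite and $\lambda_e\equiv1$. For $A\subset\cE$, let $\pi(A)$ be the proportion of members of $\cH$ that contain $A$. Put
\[
\sigma(\cH)=\sum_{k=1}^{|\cE|}\ \max_{|A|\ge k}\pi(A)^{1/|A|}.
\]

\begin{prop}\label{transitive}
We always have $\E\zeta\le2^{15}\sigma(\cH)$. If a group of permutations of $\cE$ acts transitively on $\cH$, then also $\E\zeta\ge\sigma(\cH)/600$.
\end{prop}
\begin{proof}
Let $m$ be a mass distribution. The average over $H\in\cH$ of $\sum_{\emptyset\ne A\subset H}m(A)/\pi(A)$ is at most one. Hence some $H$ satisfies $m(A)\le\pi(A)$ for all nonempty $A\subset H$. This gives $\gamma\le\sigma(\cH)$.

In the transitive case, choose for each $j\le|\cE|$ a set $A_j$ of size $j$ that maximizes $\pi$. Let $m$ spread the mass $2^{-j}$ uniformly over the orbit of $A_j$. The sum $\bar a_j$ in \eqref{aj} is then the same for all $H\in\cH$, so it equals its average $2^{-j}\pi(A_j)$. Hence $\bar\gamma\ge\sigma(\cH)/2$. Both claims follow from Theorem \ref{main}.
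\end{proof}

If all members of $\cH$ have size at most $\ell$ and $\pi(A)\le\kappa^{-|A|}$ for all $A$, then $\sigma(\cH)\le\ell/\kappa$. This is the bound of \cite{FKNP}. Taking for $\cH$ the copies of a given graph in the complete graph $K_n$, Proposition \ref{transitive} determines the expected minimum weight of a copy up to a universal factor. The graph may depend on $n$ and need not be balanced or connected. The same applies to hypergraphs.

\section{Cascades associated with differential equations}\label{equations}
A Markov cascade is associated with the equation
\begin{equation}\label{mild}
\chi(x,t)=e^{-\lambda(x)t}+\int_0^t\lambda(x)e^{-\lambda(x)\tau}\int_{S\times S}\chi(y_1,t-\tau)\,\chi(y_2,t-\tau)\,K(x,dy_1\,dy_2)\,d\tau .
\end{equation}
In this section the two marginals of $K$ need not agree. The constant $1$ is a solution. The link between explosion and uniqueness for such equations is well known \cite{Athreya,II,frac}, and Theorem \ref{tree} turns it into a criterion that involves no clocks.

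\begin{prop}\label{unique}
The constant $1$ is the only measurable $[0,1]$-valued solution of \eqref{mild} if and only if, for every initial state, the intensities a.s.\ admit a measure $\mu$ with $I_\mu\equiv\infty$ on $\partial\TT$.
\end{prop}
\begin{proof}
The Picard iterates of \eqref{mild} starting from zero are $\PP_x(\zeta_n>t)$, $n\ge0$. They increase to $\PP_x(\zeta>t)$, which is therefore the minimal nonnegative solution. Uniqueness holds exactly when this solution is identically one. Apply Theorem \ref{tree}.
\end{proof}

The choice $S=\TT$ gives the system $u_v'=\lambda_v(u_{v1}u_{v2}-u_v)$, $u_v(0)=1$, with arbitrary positive coefficients. Here $v1$ and $v2$ are the children of $v$. For this system, Proposition \ref{unique} is a nonlinear uniqueness theorem of Denjoy--Carleman type.

For the Navier--Stokes cascades, one takes $S=\mathbb R^d\setminus\{0\}$, $\lambda(\xi)=|\xi|^2$, and a positive function $h$ with $h*h=|\xi|h$. The children of $\xi$ are $\eta$ and $\xi-\eta$, where $\eta$ has density $h(\eta)h(\xi-\eta)/(|\xi|h(\xi))$. Then \eqref{mild} is the normalized Fourier form of the equation of Montgomery-Smith \cite{MS} with datum $h$. Theorems \ref{tree} and \ref{markov} apply to every such kernel.

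\begin{rem}
These results concern the cascade and its scalar equation. They do not decide uniqueness for the Navier--Stokes equations themselves, where the vector structure of the nonlinearity also enters. Moreover, as with majorizing measures for Gaussian processes, applying them to a given model requires a good choice of $m$, $\mu$ or $Q$. Theorems \ref{main} and \ref{tree} guarantee that a sharp choice of $m$ or $\mu$ always exists.
\end{rem}

\begin{thebibliography}{99}
\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu and J. Zhang, \emph{Improved bounds for the sunflower lemma}, Ann. of Math. 194 (2021).
\bibitem{ADGO} O. Amini, L. Devroye, S. Griffiths and N. Olver, \emph{On explosions in heavy-tailed branching random walks}, Ann. Probab. 41 (2013).
\bibitem{Athreya} K. B. Athreya, \emph{Discounted branching random walks}, Adv. in Appl. Probab. 17 (1985).
\bibitem{BPP} I. Benjamini, R. Pemantle and Y. Peres, \emph{Martin capacity for Markov chains}, Ann. Probab. 23 (1995).
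\bibitem{I} R. Dascaliuc, T. N. Pham, E. Thomann and E. C. Waymire, \emph{Doubly stochastic Yule cascades (Part I): The explosion problem in the time-reversible case}, arXiv:2103.06912.
\bibitem{II} R. Dascaliuc, T. N. Pham, E. Thomann and E. C. Waymire, \emph{Doubly stochastic Yule cascades (Part II): The explosion problem in the non-reversible case}, arXiv:2107.13182.
\bibitem{frac} R. Dascaliuc, T. N. Pham, E. Thomann and E. C. Waymire, \emph{Navier--Stokes equations with fractional dissipation and associated doubly stochastic Yule cascades}, arXiv:2509.10806.
\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, \emph{Thresholds versus fractional expectation-thresholds}, Ann. of Math. 194 (2021).
\bibitem{KP} J.-P. Kahane and J. Peyri\`ere, \emph{Sur certaines martingales de Benoit Mandelbrot}, Adv. Math. 22 (1976).
\bibitem{LJS} Y. Le Jan and A.-S. Sznitman, \emph{Stochastic cascades and 3-dimensional Navier--Stokes equations}, Probab. Theory Related Fields 109 (1997).
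\bibitem{Lyons} R. Lyons, \emph{Random walks, capacity and percolation on trees}, Ann. Probab. 20 (1992).
\bibitem{LPP} R. Lyons, R. Pemantle and Y. Peres, \emph{Resistance bounds for first-passage percolation and maximum flow}, J. Combin. Theory Ser. A 86 (1999).
\bibitem{MS} S. Montgomery-Smith, \emph{Finite time blow up for a Navier--Stokes like equation}, Proc. Amer. Math. Soc. 129 (2001).
\bibitem{PaPh} J. Park and H. T. Pham, \emph{A proof of the Kahn--Kalai conjecture}, J. Amer. Math. Soc. 37 (2024).
\bibitem{PaPh2} J. Park and H. T. Pham, \emph{On a conjecture of Talagrand on selector processes and a consequence on positive empirical processes}, Ann. of Math. 199 (2024).
\bibitem{PP94} R. Pemantle and Y. Peres, \emph{Domination between trees and application to an explosion problem}, Ann. Probab. 22 (1994).
\bibitem{Rudin} W. Rudin, \emph{Real and Complex Analysis}, 3rd ed., McGraw-Hill, 1987.
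\bibitem{Tal87} M. Talagrand, \emph{Regularity of Gaussian processes}, Acta Math. 159 (1987).
\bibitem{Tal10} M. Talagrand, \emph{Are many small sets explicitly small?}, Proc. 42nd ACM Symposium on Theory of Computing, 2010.
\end{thebibliography}
\end{document}
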